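\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\renewcommand{\Re}{\Real}
\renewcommand{\Im}{\Imag}
\renewcommand{\epsilon}{\varepsilon}
\providecommand{\abs}[1]{\left\lvert#1\right\rvert}
\providecommand{\set}[1]{\left\{#1\right\}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{On the Ground States and the Devil's Staircase \\ of the One-Dimensional Falicov-Kimball Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground states of the neutral one-dimensional Falicov-Kimball model at all densities, for every coupling $U \geq 50$. They are exactly the balanced (most homogeneous) ion configurations, and every other configuration can be improved by moving a single ion by one site. The earlier result of Lemberger treats one rational density at a time and needs a coupling that depends on this density. Our method uses a recursion at complex energies that resembles the one for the Schur test weights, which Hagger used for tridiagonal random operators. As a consequence we prove the conjecture that, at fixed large coupling, the density is a complete devil's staircase as a function of the chemical potential. In particular, the ground state is quasi-periodic for uncountably many chemical potentials.
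\end{abstract}

\section{Introduction}

The Falicov-Kimball model was proposed in 1969 to describe metal-insulator transitions \cite{FaKi}. It consists of classical particles on a lattice, called ions, and spinless electrons that hop in the potential of the ions. The ions do not interact directly, so any order among them is caused by the electrons. Kennedy and Lieb \cite{KeLi} and Brandt and Schmidt \cite{BrSch} proved that the ions form a chessboard at half filling, which made the model a standard example of crystallization. We refer to \cite{GrMa} and \cite{GrUe} for surveys.

In one dimension the search for ground states is an extremal problem for tridiagonal operators. Write $\omega_x = 1$ if the site $x \in \Z$ carries an ion and $\omega_x = 0$ otherwise. Up to an additive constant, the Hamiltonian of one electron is
\begin{equation} \label{A}
A_\omega = \begin{pmatrix} \ddots & \ddots & & & \\ \ddots & v_{-1} & -1 & & \\ & -1 & v_0 & -1 & \\ & & -1 & v_1 & \ddots \\ & & & \ddots & \ddots \end{pmatrix}, \qquad v_x = U\left(\tfrac{1}{2} - \omega_x\right),
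\end{equation}
where $U > 0$ is the coupling. The system is called neutral if there are as many electrons as ions. For $U > 4$ the electrons then fill the negative spectrum of $A_\omega$. The problem is to arrange the ions, at a given density $\rho$, so that the sum of the negative eigenvalues per site is minimal.

Following numerical work of Freericks and Falicov \cite{FrFa}, Lemberger \cite{Lemberger} proved that for every rational $\rho$ the most homogeneous periodic configuration is optimal once $U$ exceeds a threshold that depends on $\rho$. Away from neutrality, large coupling leads to segregation instead (see \cite{Lemberger}, \cite{FrLiUe}). The threshold in Lemberger's proof grows with the denominator of $\rho$. His theorem therefore does not describe the phase diagram at any fixed $U$, and it does not cover irrational densities. It has been conjectured that at fixed large $U$ all rational densities occur as phases and form a devil's staircase. This is supported by the computations in \cite{GrUeJe} and by Micheletti, Harris and Yeomans \cite{MiHaYe}, who argued from the leading order in $1/U$ of the many-ion interactions that the staircase is complete. To our knowledge no proof has been given for any finite $U$.

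We prove the conjecture for all $U \geq 50$. The ground state configurations are exactly the balanced sequences, and no other configuration is even stable under the motion of a single ion (Theorem \ref{groundstates}). At every density, rational or not, there is exactly one translation invariant ground state. As a function of the chemical potential, the density has a plateau at every rational number, and the plateaus cover the real line up to a set of Hausdorff dimension zero (Theorem \ref{staircase}). We have not optimized the constant $50$. Some restriction is needed, since other configurations win at small coupling and low density (see \cite{GrLeMa}, \cite{FrGrMa}).

The method has a parallel in Hagger's work on tridiagonal random operators \cite{Hagger}. To bound a numerical range over all sign configurations, he reduces the problem to a symmetric tridiagonal matrix and applies the Schur test in the form given by Szwarc \cite{Szwarc}. The test asks for weights with $g_{j+1}(1-g_j) \geq \eta_j$, where $\eta_j$ is read off from the local pattern. By following the effect of each pattern on the weights, he shows that three periodic configurations are extremal. In Section \ref{method} we reduce $A_\omega$ to a tridiagonal matrix indexed by the ions and solve the same recursion, with equality, at complex energies. If two configurations first differ after $k$ ions, the difference of their weights is the $2k$-th power of a function that is close to an explicit one, uniformly in $k$. In Section \ref{sign} this allows us to integrate along a path on which the difference is positive. No expansion in $1/U$ is needed, which is why the threshold does not depend on the density.

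In the last part we derive the phase diagram. The general scheme is known from classical lattice gases with convex repulsion, for which most homogeneous ground states go back to \cite{Hubbard} and \cite{PoUi}, and the computation of plateaus from defect energies to \cite{BaBr} and \cite{Aubry}. Related results hold for products of positive matrices (see \cite{BoMa}, \cite{HaMoSiTh}, \cite{MoSi}). In particular, unbalanced words are improved by reversing a factor in \cite{HaMoSiTh}. In our problem the corresponding quantities are complex and oscillate, and the main task is to find their sign after integration.

\subsection{Notation}

From now on $U \geq 50$ is fixed, and unspecified constants may depend on $U$. A configuration is an element of the compact space $\Omega := \set{0,1}^{\Z}$, and $A_\omega$ is the operator \eqref{A} on $\ell^2(\Z)$. The shift is given by $(S\omega)_x := \omega_{x+1}$. We call $\omega$ finite if it has finitely many ions, and $n$-separated if any two ions have distance at least $n$.

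A factor of $\omega$ is a finite word that occurs in $\omega$ at consecutive sites. For a word $p$ we write $\abs{p}$ for its length, $\abs{p}_1$ for its number of ones and $\tilde{p}$ for its reversal. Interchanging the letters $0$ and $1$ gives $\bar{p}$ and $\bar{\omega}$.

By a measure we always mean a shift invariant Borel probability measure $\nu$ on $\Omega$. Its density is $\int \omega_0 \, d\nu$.

\subsection{Balanced Configurations}

A configuration is called balanced if the numbers of ones in any two factors of equal length differ by at most one. The basic examples are the most homogeneous configurations
\begin{equation} \label{mechanical}
\omega_x = \lfloor (x+1)\rho + t \rfloor - \lfloor x\rho + t \rfloor, \qquad \rho \in [0,1], \quad t \in \R/\Z.
\end{equation}
The distribution of \eqref{mechanical} for uniformly distributed $t$ is the Sturmian measure $\nu_\rho$. It is carried by one periodic orbit if $\rho$ is rational and by quasi-periodic, non-periodic configurations otherwise. We need three known results about these sequences.

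\begin{prop} \label{balanced}
(\cite{MoHe}; see also \cite[Section 2.1]{Lothaire} and \cite{BoMa})
\begin{itemize}
\item[(i)] Every balanced configuration has a density $\rho$, characterized by $\bigl\lvert \abs{p}_1 - \rho\abs{p} \bigr\rvert \leq 1$ for all its factors $p$.
\item[(ii)] The only measure carried by the balanced configurations of density $\rho$ is $\nu_\rho$.
\item[(iii)] If $p$ is a factor of a balanced configuration, then there is an irrational $\rho$ such that $p$ is a factor of every balanced configuration of density $\rho$.
\end{itemize}
\end{prop}

\begin{prop} \label{standard}
(standard pairs, see \cite[Section 2.2]{Lothaire})\\
Let $0 < P < Q$ be coprime integers. Then there are words $v$, $w$ and $u = \tilde{u}$ with
\[vw = u01, \qquad wv = u10, \qquad \abs{vw} = Q, \qquad \abs{vw}_1 = P, \qquad P\abs{v} - Q\abs{v}_1 = 1,\]
such that the periodic configurations with periods $vw$, $(vw)^Mv$ and $(vw)^Mw$ are balanced for all $M \in \N$.
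\end{prop}

For a possibly empty word $p$, we call the word
\[1 \, \tilde{p} \, 10 \, p \, 0\]
and its reversal $0\,\tilde{p}\,01\,p\,1$ \emph{violations with core $p$}. The absence of violations is known as Markoff's condition. To \emph{repair} a violation means to exchange its two middle letters, which moves one ion by one site.

\begin{thm} \label{markoff}
(\cite{Reutenauer})\\
A configuration is balanced if and only if it contains no violation.
\end{thm}

\section{The Energy}

The off-diagonal part of $A_\omega$ has norm $2$. Thus the spectrum of $A_\omega$ is contained in the two bands $[-\frac{U}{2} - 2,-\frac{U}{2} + 2]$ and $[\frac{U}{2} - 2,\frac{U}{2} + 2]$. We put $f(t) := \min\set{t,0}$.

\begin{defn}
The energy of $\omega$ at the origin is the matrix entry $\epsilon(\omega) := f(A_\omega)_{0,0}$. If $\omega$ and $\omega'$ differ at finitely many sites, their energy difference is
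\[E(\omega' | \omega) := \sum_{x \in \Z} \bigl(\epsilon(S^x\omega') - \epsilon(S^x\omega)\bigr).\]
We call $\omega$ a \emph{ground state} if $E(\omega'|\omega) \geq 0$ whenever $\omega'$ is obtained by permuting finitely many letters of $\omega$. We call it \emph{stable} if this holds for all exchanges of two adjacent letters. The ground state energy at density $\rho \in [0,1]$ is
\[e(\rho) := \inf\set{\int \epsilon \, d\nu : \nu \text{ is a measure of density } \rho},\]
and a measure that attains this infimum is called \emph{minimizing}.
\end{defn}

Clearly $e$ is convex. If $\omega$ has $N < \infty$ ions, then $A_\omega$ has exactly $N$ negative eigenvalues, because the gap stays open when the off-diagonal part is scaled to zero. Their sum is $\sum_x \epsilon(S^x\omega)$. The same count applies to the finite section of any $A_\omega$ on $[1,L]$. The proof of Lemma \ref{local} below shows that the sum of its negative eigenvalues is $\sum_{x=1}^L \epsilon(S^x\omega) + O(1)$. So $\int \epsilon \, d\nu$ is the usual energy per site of the neutral system.

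We will use two symmetries. First, $\epsilon$ is invariant under the reflection $x \mapsto -x$. Second, conjugation by $\diag((-1)^x)$ turns $A_{\bar{\omega}}$ into $-A_\omega$. Since $f(-t) = f(t) - t$, this gives
\begin{equation} \label{symmetry}
\epsilon(\bar{\omega}) = \epsilon(\omega) - U\left(\tfrac{1}{2} - \omega_0\right).
\end{equation}
In particular, $\omega$ is stable if and only if $\bar{\omega}$ is, and $e(1-\rho) - e(\rho)$ is an affine function of $\rho$.

\subsection{Locality and Approximation Results}

The results of this subsection are standard for lattice systems with exponentially decaying interactions. We include the proofs for completeness.

\begin{lem} \label{local}
Let $\theta := 4/U$. There is a constant $c_1$ such that $\abs{\epsilon(\omega) - \epsilon(\omega')} \leq c_1\theta^R$ whenever $\omega$ and $\omega'$ agree on $(-R,R)$, $R \geq 0$.
\end{lem}

\begin{proof}
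We have $f(A_\omega) = \frac{1}{2\pi i}\oint z(z - A_\omega)^{-1} \, dz$, integrated over the circle $\abs{z + \frac{U}{2}} = \frac{U}{2}$. On this circle $\abs{z - v_x} \geq \frac{U}{2}$ for all $x$. Expand the resolvent in a Neumann series with respect to the off-diagonal part. The term of order $j$ has norm at most $\frac{2}{U}\theta^j$, and its entry at $(0,0)$ only depends on $\omega_{-j}, \ldots, \omega_j$.
\end{proof}

It follows that the series for $E(\omega'|\omega)$ converges. It depends continuously on $(\omega,\omega')$ as long as the two configurations agree outside a fixed finite set, and changing one letter changes the energy by a bounded amount. Moreover, there is a constant $c_2$ with
\begin{equation} \label{interval}
\sum_{x \in J} \abs{\epsilon(S^x\omega) - \epsilon(S^x\omega')} \leq c_2
\end{equation}
whenever $\omega$ and $\omega'$ agree on a bounded or unbounded interval $J$.

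\begin{prop} \label{general}
The following statements hold:
\begin{itemize}
\item[(i)] Let $\omega^L \to \omega$ and $R_L \to \infty$. If no permutation of the letters in $[-R_L,R_L]$ lowers the energy of $\omega^L$, then $\omega$ is a ground state. In particular, the ground states form a closed, shift invariant set.
\item[(ii)] If $\omega$ is a ground state and $\frac{1}{L}\sum_{x=1}^L \delta_{S^x\omega}$ converges weakly to $\nu_*$, then $\nu_*$ is minimizing.
\item[(iii)] Every configuration in the support of a minimizing measure is stable.
\end{itemize}
\end{prop}

\begin{proof}
(i) follows from the continuity of $E$.

(ii) Let $\nu$ be a measure with the same density $\rho$ as $\nu_*$ and let $M \in \N$. Choose independent configurations $\eta^j$, $j \in \Z$, with distribution $\nu$, and let $\eta$ agree with $\eta^j$ on $(jM,(j+1)M]$. By \eqref{interval} and the law of large numbers, almost surely $\eta$ has $\rho L + o(L)$ ions in $[1,L]$ and
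\[\limsup_{L \to \infty} \frac{1}{L}\sum_{x=1}^L \epsilon(S^x\eta) \leq \int \epsilon \, d\nu + \frac{c_2}{M}.\]
Replace $\omega$ by such an $\eta$ on $[1,L]$, and change $o(L)$ letters there to restore the number of ions. This cannot lower the energy of $\omega$. Using \eqref{interval} again, dividing by $L$ and letting $L \to \infty$, we get $\int \epsilon \, d\nu_* \leq \int \epsilon \, d\nu + c_2/M$. Now let $M \to \infty$.

(iii) Assume that $\omega$ is in the support of $\nu$ and that exchanging $\omega_0$ and $\omega_1$ lowers the energy. By continuity there are $R \geq 1$ and $c > 0$ such that this exchange lowers the energy by at least $c$ on the cylinder $Z$ of all configurations that agree with $\omega$ on $[-R,R]$. Take $\eta$ with distribution $\nu$ and exchange $\eta_x$ and $\eta_{x+1}$ for all $x \in (2R+1)\Z$ with $S^x\eta \in Z$. The windows $[x-R,x+R]$ are disjoint, so every exchange gains at least $c$, whichever of the others have been carried out. Averaging the new distribution over $2R+1$ shifts gives a measure of the same density. Comparing sums over $[1,L]$ by means of \eqref{interval}, we see that its energy is at most $\int \epsilon \, d\nu - c\nu(Z)/(2R+1)$. Since $\nu(Z) > 0$, the measure $\nu$ is not minimizing.
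\end{proof}

\subsection{A Method to Compare the Energies of Two Configurations} \label{method}

Define $\kappa \in (0,1)$ by $U = \kappa^{-1} - \kappa$, so that $\kappa < \frac{1}{50}$. We parametrize the energies $z$ outside the upper band by
\begin{equation} \label{parameter}
z = \frac{U}{2} - q - \frac{1}{q}, \qquad q = \kappa\xi, \qquad 0 < \abs{q} < 1.
\end{equation}
The bound state of a single ion corresponds to $\xi = 1$, and $\Im z > 0$ if $\Im\xi > 0$. We also put
\begin{equation} \label{r}
r := \frac{U}{q^{-1} - q - U} = \frac{(1-\kappa^2)\xi}{(1-\xi)(1+\kappa^2\xi)}, \qquad \text{so that} \qquad 1 + r = \frac{1-q^2}{(1-\xi)(1+\kappa^2\xi)}.
\end{equation}

Let $\omega$ be finite with ions at $x_1 < \ldots < x_N$. Then $A_\omega$ is a perturbation of rank $N$ of the operator $A_0$ without ions, and $(A_0 - z)^{-1}$ has the entries $q^{\abs{x-y}}/(q^{-1} - q)$. Let $K := (q^{\abs{x_i - x_j}})_{i,j=1}^N$. The negative eigenvalues of $A_\omega$ thus correspond, with multiplicity, to the zeros of the perturbation determinant
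\begin{equation} \label{perturbation}
\det\left(I - \frac{U}{q^{-1} - q}K\right) = \frac{\det B_\omega}{(1+r)^N}, \qquad B_\omega := (1+r)I - rK.
\end{equation}
The left-hand side is holomorphic for $\abs{q} < 1$.

The matrix $B_\omega$ can be made tridiagonal. Put $q_j := q^{x_{j+1} - x_j}$ and let $T$ be lower bidiagonal with $T_{j,j} = 1$ and $T_{j+1,j} = -q_j$. Then $TKT^{\top} = \diag(1,1-q_1^2,\ldots,1-q_{N-1}^2)$. Hence $C := TB_\omega T^{\top}$ is symmetric and tridiagonal with
\[C_{1,1} = 1, \qquad C_{j+1,j+1} = 1 + (1+2r)q_j^2, \qquad C_{j,j+1} = -(1+r)q_j,\]
and it has the same leading principal minors as $B_\omega$. The quotients $\pi_j$ of consecutive minors satisfy
\begin{equation} \label{pivots}
\pi_1 = 1, \qquad \pi_{j+1} = C_{j+1,j+1} - \frac{C_{j,j+1}^2}{\pi_j}.
\end{equation}
If we write $\pi_j = C_{j,j}(1 - \hat{g}_j)$, this becomes
\[\hat{g}_1 = 0, \qquad \hat{g}_{j+1}(1 - \hat{g}_j) = \frac{C_{j,j+1}^2}{C_{j,j}C_{j+1,j+1}},\]
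which is the recursion for the Schur test weights in \cite{Szwarc} and \cite[Section 2.3]{Hagger}. For our purpose the normalization $\pi_j = 1 - r^2g_j$ is more convenient. It turns \eqref{pivots} into
\begin{equation} \label{recursion}
g_1 = 0, \qquad g_{j+1} = q_j^2F(g_j), \qquad F(g) := \frac{1 + (1+2r)g}{1 - r^2g}.
\end{equation}
The weight $g_j$ depends on the distances between consecutive ions, read from $x_j$ to the left. For a finite sequence $a = (a_1,a_2,\ldots)$ of positive integers we therefore write $a^{(j)} := (a_j,a_{j+1},\ldots)$ and define
\[g(\emptyset) := 0, \qquad g(a) := q^{2a_1}F\bigl(g(a^{(2)})\bigr).\]
We estimate these weights on the annuli
\[D_n := \set{\xi \in \C : \frac{1}{4n+6} < \abs{\xi - 1} < 4}, \qquad n \in \N.\]
The proof uses an invariant disk, as in Worpitzky's theorem on continued fractions (see \cite{Wall}).

\begin{lem} \label{weights}
If all entries of $a$ are at least $n$, then $g(a)$ is holomorphic on $D_n$, real on $D_n \cap \R$, and satisfies
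\[\abs{r^2g(a)} \leq 0.072, \qquad \abs{(1+2r)g(a)} \leq 0.072, \qquad \abs{F(g(a)) - 1} \leq 0.16.\]
\end{lem}

\begin{proof}
Let $\xi \in D_n$ and $t := \abs{\xi - 1}$. Then $\abs{q} \leq \frac{1}{10}$, $\abs{\kappa^2\xi} \leq \frac{1}{500}$ and
\[\frac{\abs{\xi}^2}{\abs{\xi-1}} \leq t + 2 + \frac{1}{t} \leq 4n + 8.1 \leq 12.1\,n.\]
By \eqref{r} we get $\abs{q^nr} \leq 10^{1-n} \cdot \frac{12.1\,n}{49.9} \leq 0.243$. Therefore
\[\abs{q^{2n}r^2} \leq 0.06, \qquad \abs{q^{2n}(1+2r)} \leq 0.01 + 0.2 \cdot 0.243 \leq 0.06.\]
Now assume $\abs{g} \leq 1.2\abs{q}^{2n}$. Then $\abs{r^2g}$ and $\abs{(1+2r)g}$ are at most $0.072$, and so $\abs{F(g) - 1} \leq \frac{0.144}{0.928} \leq 0.16$. This implies $\abs{q^{2d}F(g)} \leq 1.2\abs{q}^{2n}$ for all $d \geq n$. The lemma follows by induction on the length of $a$.
\end{proof}

The position of a single ion enters the determinant only through the weights on its two sides.

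\begin{lem} \label{determinant}
Let $\omega$ be finite and $n$-separated and let $\xi \in D_n$. Then $B_\omega$ is invertible. Fix one ion and let $a$ and $b$ be the sequences of distances read from it to the left and to the right. Let $B_-$ and $B_+$ be the principal submatrices of $B_\omega$ that belong to the ions on its left and on its right. Then
\[\det B_\omega = \det B_- \cdot \det B_+ \cdot \Phi\bigl(g(a),g(b)\bigr), \qquad \Phi(g,g') := 1 - r^2(g + g') - r^2(1+2r)gg',\]
where an empty determinant is equal to $1$.
\end{lem}

\begin{proof}
By \eqref{pivots}, \eqref{recursion} and Lemma \ref{weights}, we have $\det B_\omega = \prod_j (1 - r^2g_j) \neq 0$. The same applies to $B_\pm$.

Let $x$ be the position of the chosen ion and define the column vectors $y_- := (q^{x - x_j})_{x_j < x}$ and $y_+ := (q^{x_j - x})_{x_j > x}$. Then
\[B_\omega = \begin{pmatrix} B_- & -ry_- & -ry_-y_+^{\top} \\ -ry_-^{\top} & 1 & -ry_+^{\top} \\ -ry_+y_-^{\top} & -ry_+ & B_+ \end{pmatrix}.\]
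By the Schur complement formula, the quotient $\pi_j = 1 - r^2g(a)$ at the chosen ion equals $1 - r^2y_-^{\top}B_-^{-1}y_-$. Thus $y_-^{\top}B_-^{-1}y_- = g(a)$, first for $\xi \neq 0$ and then by continuity. By reflection, $y_+^{\top}B_+^{-1}y_+ = g(b)$. Since $B_\omega - \diag(B_-,1,B_+)$ factors through $\C^3$, Sylvester's determinant identity gives
\[\frac{\det B_\omega}{\det B_-\det B_+} = \det\begin{pmatrix} 1 & -r & -rg(b) \\ -rg(a) & 1 & -rg(b) \\ -rg(a) & -r & 1 \end{pmatrix} = \Phi\bigl(g(a),g(b)\bigr).\qedhere\]
\end{proof}

We can now compute the effect of repairing a violation. For a word $p$ we put
\[\alpha(p) := \frac{\abs{p} + 2}{\abs{p}_1 + 1}.\]
This is the reciprocal of the ion density in a violation with core $p$.

\begin{prop} \label{formula}
Let $\omega$ be $n$-separated and let $\omega'$ be obtained from $\omega$ by repairing a violation with core $p$. Put $k := \abs{p}_1 + 1$ and $\alpha := \alpha(p)$. Then there are $c > 0$ and a holomorphic function $\psi$ on $D_n$, real on $D_n \cap \R$ and with $\abs{\psi} \leq \frac{1}{5}$, such that
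\begin{equation} \label{X}
X(\xi) := c\,\frac{\xi^{2\alpha k}}{(\xi-1)^{2k}}\exp\bigl(2k\psi(\xi)\bigr)
\end{equation}
satisfies $\abs{X} \leq \frac{1}{2}$ and
\begin{equation} \label{contour}
E(\omega'|\omega) = \frac{1}{2\pi i}\oint z(\xi)\frac{X'(\xi)}{1 + X(\xi)} \, d\xi.
\end{equation}
The integral may be taken over any closed rectifiable path in $D_n$ with winding number one around the point $1$.
\end{prop}

\begin{proof}
By reflection we may assume that the violation is $1\tilde{p}10p0$, so that an ion moves from $x$ to $x+1$. First let $\omega$ be finite. Let $a$ be the sequence of distances read from $x$ to the left in $\omega$, and let $b$ be the sequence read from $x+1$ to the right in $\omega'$. Then $a_j = b_j$ for $j < k$, and either $b_k > a_k$ or $b$ has only $k-1$ entries. In particular, $\omega'$ is $n$-separated. Moreover,
\[m := a_1 + \ldots + a_k = \abs{p} + 1 = \alpha k - 1.\]
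Increasing the first entry of a sequence by one multiplies its weight by $q^2$. Lemma \ref{determinant} therefore gives
\begin{equation} \label{quotient}
X := \frac{\det B_{\omega'}}{\det B_\omega} - 1 = \frac{\Phi(q^2g(a),g(b))}{\Phi(g(a),q^2g(b))} - 1 = \frac{r^2(1-q^2)(g(a) - g(b))}{\Phi(g(a),q^2g(b))}.
\end{equation}
By Lemma \ref{weights}, both values of $\Phi$ are within $0.072 + 0.01 \cdot 0.072 \cdot 1.072 \leq 0.073$ of $1$. Hence $\abs{X} \leq \frac{1}{2}$.

Next we follow the difference of the weights along the core. Applying the identity
\[F(g) - F(g') = \frac{(1+r)^2(g - g')}{(1 - r^2g)(1 - r^2g')}\]
$k-1$ times, we obtain
\[g(a) - g(b) = q^{2m}(1+r)^{2k-2}\,\frac{\Theta}{\Pi},\]
where
\[\Theta := F\bigl(g(a^{(k+1)})\bigr) - q^{2(b_k - a_k)}F\bigl(g(b^{(k+1)})\bigr), \qquad \Pi := \prod_{j=2}^k \bigl(1 - r^2g(a^{(j)})\bigr)\bigl(1 - r^2g(b^{(j)})\bigr).\]
The second term of $\Theta$ is omitted if $b$ has only $k-1$ entries. Together with \eqref{r} and \eqref{quotient}, this gives \eqref{X} with $c = \kappa^{2m}(1-\kappa^2)^2$ and
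\[\exp(2k\psi) = \frac{(1-q^2)^{2k-1}\,\Theta}{(1+\kappa^2\xi)^{2k}\;\Pi\;\Phi(g(a),q^2g(b))}.\]
We define $\psi$ by taking the principal logarithm of each factor. Then $\psi$ is holomorphic on $D_n$ and real on $D_n \cap \R$. The $2k-1$ factors of $\Pi \cdot \Phi$ are within $0.073$ of $1$, and $\abs{\Theta - 1} \leq 0.16 + 0.01 \cdot 1.16 \leq 0.172$. Using $\abs{\log(1+s)} \leq \frac{\abs{s}}{1 - \abs{s}}$, we get
\[2k\abs{\psi} \leq (2k-1)(0.011 + 0.08) + 2k \cdot 0.003 + 0.21 \leq \frac{2k}{5}.\]

A negative eigenvalue of $A_\omega$ or $A_{\omega'}$ satisfies $q + q^{-1} \geq U - 2$, and so $0 < \xi < \frac{U+1}{U-3} < 2$. By \eqref{perturbation} and Lemma \ref{determinant}, this $\xi$ is not in $D_n$. It thus lies inside the circle $\abs{\xi - 1} = \frac{1}{2}$. Since $1 + X$ is the quotient of the two perturbation determinants, the residue theorem proves \eqref{contour} for this circle.

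If $\omega$ is not finite, remove all ions outside $[-L,L]$ and let $L \to \infty$. The energy differences converge to $E(\omega'|\omega)$ by Lemma \ref{local}. By Montel's theorem, a subsequence of the functions $\psi$ converges locally uniformly on $D_n$. All bounds and the identity \eqref{contour} carry over to the limit.

Finally, the simple pole of $z$ at $\xi = 0$ is cancelled by the zero of $X'$. So the integrand is holomorphic on $D_n$ and the circle may be replaced by any path as stated.
\end{proof}

\subsection{The Sign of the Energy Difference} \label{sign}

For large $k$ the factor $\exp(2k\psi)$ can be far from $1$, so it cannot be treated as an error term. We use instead the exact path of steepest descent of $X$. For $\psi = 0$ this path starts at the saddle point $\xi = 1 + \frac{1}{\alpha-1}$. The condition $\alpha \leq n+2$ below keeps the saddle point away from the eigenvalues.

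\begin{lem} \label{path}
Let $X$ be as in Proposition \ref{formula} and assume $2 \leq \alpha \leq n+2$. Then there are $\tau_0 > 0$ and a rectifiable path $\gamma \colon [0,\tau_0] \to D_n$ with the following properties:
\begin{itemize}
\item $X(\gamma(\tau)) = \tau$ for all $\tau \in [0,\tau_0]$,
\item $\gamma(0) = 0$ and $\gamma(\tau_0) \in (1,3)$,
\item $\Im\gamma(\tau) > 0$ for all $\tau \in (0,\tau_0)$.
\end{itemize}
\end{lem}

\begin{proof}
Put $t_0 := \frac{1}{2\alpha-1}$ and consider the half annulus
\[H := \set{\xi = 1 + t\exp(i\beta) : t_0 \leq t \leq 2, \ 0 \leq \beta \leq \pi}.\]
Since $\alpha \leq n+2$, the set $D_n$ contains the annulus $\frac{t_0}{2} < \abs{\xi-1} < 4$. Cauchy's estimate for $\lambda \mapsto \psi(1 + \exp\lambda)$ on disks of radius $\log 2$ yields
\[\abs{(\xi-1)\psi'(\xi)} \leq \frac{1}{5\log 2} < 0.3 \qquad \text{for } \xi \in H.\]
On $H \setminus \set{0}$ we define
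\[h(\xi) := \alpha\arg\xi - \arg(\xi-1) + \Im\psi(\xi), \qquad \Lambda(\xi) := \alpha\frac{\xi-1}{\xi} - 1 + (\xi-1)\psi'(\xi),\]
with arguments in $[0,\pi]$. Then $2kh$ is a continuous argument of $X$, and
\begin{equation} \label{CR}
\frac{\partial h}{\partial\beta} = \frac{t}{2k}\frac{\partial\log\abs{X}}{\partial t} = \Re\Lambda.
\end{equation}
The map $\xi \mapsto \frac{\xi-1}{\xi}$ sends the circle $\abs{\xi-1} = t \neq 1$ to the circle that has a diameter with endpoints $\frac{t}{t+1}$ and $\frac{t}{t-1}$. Therefore
\[\Re\Lambda \leq \tfrac{1}{2} - 1 + 0.3 < 0 \quad \text{for } t = t_0, \qquad \Re\Lambda \geq \tfrac{4}{3} - 1 - 0.3 > 0 \quad \text{for } t = 2.\]

The function $h$ vanishes on the segment $J := [1+t_0,3]$. It has no other zero on $\partial H \setminus \set{0}$. Indeed, by \eqref{CR} it is negative on the inner and positive on the outer semicircle for $\beta > 0$. It equals $-\pi$ on $(0,1-t_0]$ and $(\alpha-1)\pi$ on $[-1,0)$.

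On $J$ the function $X$ is positive. By \eqref{CR} it decreases at the left endpoint and increases at the right endpoint. So $\tau_0 := \min_J X$ is attained at an interior point $\xi_0$ of $J$. There $X - \tau_0$ has a zero of even order with positive leading coefficient. Hence, for $\tau$ slightly smaller than $\tau_0$, the equation $X(\gamma(\tau)) = \tau$ has a continuous solution in the interior of $H$ that tends to $\xi_0$ as $\tau \to \tau_0$.

We continue this solution as $\tau$ decreases. This is possible as long as it stays in the compact set $H$, because $X$ is holomorphic and non-constant near $H$. At each of the finitely many critical points we may take any branch, and the local normal form of $X$ shows that the resulting path is rectifiable. As long as $\tau > 0$, we have $2kh(\gamma(\tau)) \in 2\pi\Z$ and thus $h(\gamma(\tau)) = 0$ by continuity. For $0 < \tau < \tau_0$ the path can therefore meet $\partial H$ only in $J$, which is excluded by the definition of $\tau_0$. So it stays in the interior of $H$ and ends, for $\tau = 0$, at the only zero of $X$ in $H$, which is $0$.
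\end{proof}

\begin{thm} \label{repair}
Let $\omega$ be $n$-separated and let $\omega'$ be obtained from $\omega$ by repairing a violation with core $p$. If $2 \leq \alpha(p) \leq n+2$, then $E(\omega'|\omega) < 0$.
\end{thm}

\begin{proof}
Follow the path of Lemma \ref{path} from $\gamma(\tau_0)$ to $0$ and return along its complex conjugate. This closed path has winding number one around $1$. Substituting $\tau = X(\xi)$ in \eqref{contour} and using $z(\bar{\xi}) = \overline{z(\xi)}$, we get
\[E(\omega'|\omega) = -\frac{1}{\pi}\int_0^{\tau_0} \frac{\Im z(\gamma(\tau))}{1 + \tau} \, d\tau.\]
The integrand is positive by \eqref{parameter}.
\end{proof}

\section{The Neutral Falicov-Kimball Chain}

Theorem \ref{repair} allows cores of arbitrary length, but it only applies if the ion density in the violation is comparable to the largest local density in $\omega$. We first show that such a violation can always be found. The phase diagram is then derived in Section \ref{complete}.

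\subsection{Computation of the Ground States}

The aim of this subsection is the following theorem.

\begin{thm} \label{groundstates}
Let $U \geq 50$ and $\omega \in \Omega$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $\omega$ is a ground state,
\item[(ii)] $\omega$ is stable,
\item[(iii)] $\omega$ is balanced.
\end{itemize}
Moreover, $e(\rho) = \int \epsilon \, d\nu_\rho$ for all $\rho \in [0,1]$.
\end{thm}

Its proof needs a refinement of Theorem \ref{markoff}.

\begin{lem} \label{choice}
If $\omega$ is not balanced, then there is an $n \in \N$ such that one of the configurations $\omega$ and $\bar{\omega}$ is $n$-separated and contains a violation whose core $p$ satisfies $2 \leq \alpha(p) \leq n+2$.
\end{lem}

\begin{proof}
An unbalanced configuration has at least two ions. Let $n$ be the smallest distance between two of them. We first prove the following claim: if $0^{n+1}$ is a factor of $\omega$, then $\omega$ contains a violation whose core is a prefix of $0^{n-1}10^n10^n\ldots$

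Choose an occurrence of $10^{n-1}1$ and an occurrence of $0^{n+1}$ as close to each other as possible. All distances between consecutive ions in between are then equal to $n+1$. So for some $j \geq 0$ the word
\[W_j := 10^{n-1}1(0^n1)^j0^{n+1}\]
or its reversal is a factor of $\omega$. Let $j$ be minimal with this property. After a reflection we may assume that $W_j$ itself occurs. Consider the second letter $1$ of $W_j$ together with the $0$ that follows it. Let $s_-$ and $s_+$ be the infinite words read outwards from this pair to the left and to the right. Then $s_+$ begins with $0^{n-1}(10^n)^j0$, and $s_-$ begins with $0^{n-1}1$.

Assume that $s_-$ also begins with $0^{n-1}(10^n)^j0$, or that it has the letter $0$ at the first place where it deviates from this word. In both cases $s_-$ begins with $0^{n-1}(10^n)^i0$ for some $1 \leq i \leq j$. Then $1s_-$ begins with $W_{i-1}$, which contradicts the choice of $j$. So there is a prefix $p$ of $0^{n-1}(10^n)^j$ such that $s_-$ begins with $p1$ and $s_+$ begins with $p0$. This proves the claim.

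Now suppose that $\omega$ contains both $00$ and $11$. Then $n = 1$, and the claim provides a violation whose core $p$ is a prefix of $1010\ldots$ The configuration $\bar{\omega}$ is trivially $1$-separated and contains a violation with core $\bar{p}$. We have $\alpha(\bar{p}) = 2$ if $\abs{p}$ is even, and $\alpha(\bar{p}) = \frac{2i+3}{i+1} \in [2,3]$ if $\abs{p} = 2i+1$.

Otherwise we may assume, after passing to $\bar{\omega}$ if necessary, that $11$ is not a factor. Then $n \geq 2$. There is a violation whose core $p$ does not contain $0^{n+1}$. This follows from the claim if $0^{n+1}$ is a factor of $\omega$, and from Theorem \ref{markoff} if it is not. With $k = \abs{p}_1 + 1$ we get $\abs{p} + 1 \leq (n+1)k$, and thus $\alpha(p) \leq n+2$. On the other hand, $1p1$ or its reversal is a factor of $\omega$. Hence $\abs{p} + 1 \geq nk$, and thus $\alpha(p) \geq 2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groundstates}]
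Clearly (i) implies (ii). By Lemma \ref{choice}, Theorem \ref{repair} and \eqref{symmetry}, (ii) implies (iii).

Next we construct a balanced ground state of any given density $\rho$. Let $\omega^L$ have minimal energy among the configurations that have exactly $\lfloor\rho L\rfloor$ ions, all of them in $[1,L]$. Fix $R \in \N$ and consider the windows of $R$ consecutive sites in $[\sqrt{L},L - \sqrt{L}]$. The average number of ions in these windows tends to $\rho R$ as $L \to \infty$, and the numbers in two consecutive windows differ by at most one. For large $L$ there is therefore a window whose number of ions is within $1$ of $\rho R$. Shift this window to $[1,R]$ and pass to a limit point as $L \to \infty$. By Proposition \ref{general}(i) the limit is a ground state. It is thus balanced, and its density is within $2/R$ of $\rho$ by Proposition \ref{balanced}(i). A further limit point as $R \to \infty$ is a balanced ground state of density $\rho$.

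By Proposition \ref{balanced}(iii), every balanced configuration is a limit of shifts of the ground states just constructed. So (iii) implies (i) by Proposition \ref{general}(i).

Finally, let $\omega$ be balanced of density $\rho$. Every limit point of $\frac{1}{L}\sum_{x=1}^L \delta_{S^x\omega}$ is carried by the closed set of balanced configurations of density $\rho$, and hence equals $\nu_\rho$. By Proposition \ref{general}(ii), $\nu_\rho$ is minimizing.
\end{proof}

\subsection{A proof that the staircase is complete} \label{complete}

Theorem \ref{groundstates} does not yet exclude that a mixture of two densities has the same energy as a homogeneous state. To rule this out, we study the one-sided derivatives $e'_-$ and $e'_+$ of the convex function $e$.

\begin{prop} \label{corner}
If $\rho \in (0,1)$ is rational, then $e'_-(\rho) < e'_+(\rho)$.
\end{prop}

\begin{proof}
By \eqref{symmetry} we may assume $\rho = P/Q \leq \frac{1}{2}$ with $P$ and $Q$ coprime. Let $u$, $v$ and $w$ be as in Proposition \ref{standard}. For $M \geq 0$ define
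\[\omega^M := \ldots (u01)(u01)\,(u10)^M\,(u01)(u01)\ldots,\]
where the middle block starts at a fixed site. The periodic configuration $\omega^0$ is balanced of density $\rho$, so it is $\lfloor Q/P \rfloor$-separated. Since $\omega^M$ arises from it by moving some ions one step to the left, $\omega^M$ is $n$-separated for $n := \lfloor Q/P \rfloor - 1 \geq 1$.

For $M \geq 1$ the last two letters of the middle block are the middle letters of a violation with core $p = (u01)^{M-1}u$. Repairing it gives $\omega^{M-1}$, and $\alpha(p) = Q/P \in [2,n+2]$. Theorem \ref{repair} yields
\begin{equation} \label{increasing}
0 < E(\omega^1|\omega^0) < E(\omega^2|\omega^0) < \ldots
\end{equation}

We now identify the limit of this sequence. By Theorem \ref{groundstates}, the energy of $\omega^0$ per period is $Qe(\rho)$. Insert one copy of $v$ between two periods $vw$ of $\omega^0$. Sum the energies of the sites in the central factor $(vw)^jv(vw)^j$ and subtract $2jQe(\rho)$. By Lemma \ref{local} the result converges to a number $d_v$ as $j \to \infty$. Define $d_w$ in the same way. Lemma \ref{local} also shows that the contributions of insertions at least $M-1$ periods apart add up, with an error per insertion that tends to zero as $M \to \infty$. Since $(u10)^M = w(vw)^{M-1}v$, we obtain
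\begin{equation} \label{limit}
\lim_{M \to \infty} E(\omega^M|\omega^0) = d_v + d_w - Qe(\rho).
\end{equation}

The configuration with period $(vw)^Mv$ is balanced. Its period has length $L_M := MQ + \abs{v}$ and its density is $\rho_M := \rho - \frac{1}{QL_M}$. Computing its energy per period in two ways gives
\[L_Me(\rho_M) = MQe(\rho) + d_v + o(1).\]
Subtracting $L_Me(\rho)$ and letting $M \to \infty$, we get $-e'_-(\rho)/Q = d_v - \abs{v}e(\rho)$. In the same way, the periods $(vw)^Mw$ give $e'_+(\rho)/Q = d_w - \abs{w}e(\rho)$. Hence
\[e'_+(\rho) - e'_-(\rho) = Q\bigl(d_v + d_w - Qe(\rho)\bigr),\]
which is positive by \eqref{increasing} and \eqref{limit}.
\end{proof}

Between the corners at fractions with small denominators, $e$ is almost affine.

\begin{prop} \label{flat}
The function $e$ is Lipschitz continuous. There is a constant $c_3$ such that
\[e'_-(\rho_2) - e'_+(\rho_1) \leq c_3R^2\theta^R\]
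whenever $R \geq 1$ and $\rho_1 < \rho_2$ are consecutive among the fractions in $[0,1]$ with denominator at most $2R+1$.
\end{prop}

\begin{proof}
By Lemma \ref{local} we can write $\epsilon$ as a telescoping series $\sum_{j \geq 0}\epsilon_j$, where $\epsilon_j$ only depends on $\omega_{-j},\ldots,\omega_j$ and $\sup\abs{\epsilon_j} = O(\theta^j)$. By Theorem \ref{groundstates} we have $e = \sum_j e_j$ with $e_j(\rho) := \int \epsilon_j \, d\nu_\rho$. Each $e_j$ is continuous by \eqref{mechanical} and dominated convergence.

The $2j+2$ points $-x\rho$, $-j \leq x \leq j+1$, cut $\R/\Z$ into arcs. The word $\omega_{-j}\ldots\omega_j$ in \eqref{mechanical} only depends on the arc that contains $t$. Two of the points can only coincide if $\rho$ is a fraction with denominator at most $2j+1$. Between two consecutive such fractions, each arc keeps its word, and its length is an affine function of $\rho$ with slope at most $2j+1$ in absolute value. Thus $e_j$ is affine there, and for $j \geq 1$ it has Lipschitz constant $O(j^2\theta^j)$ on $[0,1]$.

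This proves the first assertion. On $[\rho_1,\rho_2]$ the terms with $j \leq R$ are affine, and the sum of the remaining terms has Lipschitz constant $O(R^2\theta^R)$. This proves the second.
\end{proof}

We can now describe the phase diagram. As long as the chemical potential of the electrons lies between the two bands, the system is neutral and only the sum $\mu$ of the chemical potentials of electrons and ions matters.

\begin{thm} \label{staircase}
Let $U \geq 50$.
\begin{itemize}
\item[(i)] For every $\rho \in [0,1]$, the only minimizing measure of density $\rho$ is $\nu_\rho$.
\item[(ii)] For every $\mu \in \R$, exactly one measure $\nu$ minimizes $\int (\epsilon(\omega) - \mu\omega_0) \, d\nu$. It is a Sturmian measure $\nu_{\rho(\mu)}$.
\item[(iii)] The function $\mu \mapsto \rho(\mu)$ is continuous and non-decreasing. It takes every rational value in $[0,1]$ on an interval of positive length and every irrational value at exactly one point. It is locally constant outside a set of Hausdorff dimension zero.
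\end{itemize}
\end{thm}

\begin{proof}
By Proposition \ref{corner}, $e$ is not affine on any interval, so it is strictly convex.

(i) Let $\nu$ be minimizing with density $\rho$. By Proposition \ref{general}(iii) and Theorem \ref{groundstates}, it is carried by balanced configurations. Conditioning on their density and using Proposition \ref{balanced}(ii), we get $\nu = \int \nu_s \, d\lambda(s)$ for a probability distribution $\lambda$ on $[0,1]$ with mean $\rho$. Thus $e(\rho) = \int e(s) \, d\lambda(s)$. By strict convexity, $\lambda$ is concentrated at $\rho$.

(ii) The continuous and strictly convex function $\rho \mapsto e(\rho) - \mu\rho$ has a unique minimizer $\rho(\mu)$. Now apply (i).

(iii) Put $e'_-(0) := -\infty$ and $e'_+(1) := \infty$. Then $\rho(\mu) = \rho$ if and only if $e'_-(\rho) \leq \mu \leq e'_+(\rho)$. So the function is non-decreasing and maps $\R$ onto $[0,1]$, and it is therefore continuous. Proposition \ref{corner} gives the plateaus at rational values. Letting $R \to \infty$ in Proposition \ref{flat} shows $e'_-(\rho) = e'_+(\rho)$ for irrational $\rho$.

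For every $R$, the points near which the function is not constant are covered by the intervals $[e'_+(\rho_1),e'_-(\rho_2)]$ of Proposition \ref{flat}. There are $O(R^2)$ of them, each of length $O(R^2\theta^R)$. Since $R^2(R^2\theta^R)^s \to 0$ for every $s > 0$, this set has Hausdorff dimension zero.
\end{proof}

Applying part (i) to periodic orbits, we obtain Lemberger's theorem with a threshold that is independent of the density. Parts (ii) and (iii) add the quasi-periodic phases.

\begin{cor}
Let $U \geq 50$. Among all periodic configurations of a given rational density, the most homogeneous one and its shifts are the only minimizers of the energy per site. For uncountably many chemical potentials, the unique translation invariant ground state is quasi-periodic and no periodic configuration attains its energy.
\end{cor}

\end{document}
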